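\documentclass[10pt, a4paper]{amsproc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Kbar}{\overline{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Arithmetic in periodic difference fields]{Arithmetic in periodic difference fields and Hilbert's tenth problem for one Galois automorphism}
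\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
This paper treats the decision problem for a field equipped with a single automorphism all of whose orbits are finite.
We show that every such structure interprets arithmetic, provided that the automorphism has infinite order and the field is not algebraic over a finite field.
Hence the algebraic closure of an infinite finitely generated field with one Galois automorphism is decidable exactly when the automorphism has order at most two.
For almost all Galois automorphisms, in every characteristic, we also reduce Hilbert's tenth problem to the solvability of difference equations.
In positive characteristic the reduction uses norms in Kummer extensions and the endomorphisms of a supersingular elliptic curve.
These results extend the undecidability theorem of Cherlin and Jarden, which requires two automorphisms, to the remaining case of one.
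\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

This paper is concerned with the elementary theory of a field together with one of its Galois automorphisms.
Let $K$ be a field with algebraic closure $\Kbar$, and put $G_K = \Aut(\Kbar / K)$.
For $\sigma \in G_K^e$, we view $(\Kbar, \sigma)$ as a structure for the language of rings with $e$ additional function symbols.
The words \textit{almost all} refer to the normalized Haar measure on $G_K^e$.
The \textit{almost sure theory} of $(\Kbar, \sigma)$ consists of the sentences that hold for almost all $\sigma$.

For $e = 1$, these structures belong to the following class.

\begin{definition}
A \textit{periodic difference field} is a pair $(L, \sigma)$ of a field $L$ and an automorphism $\sigma$ of $L$ all of whose orbits are finite.
A \textit{difference equation} is a polynomial equation in finitely many unknowns and their images under powers of $\sigma$.
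\end{definition}

Jarden and Kiehne~\cite{JK} proved that, for every $e$, one can decide whether a sentence of the language of rings holds in the fixed field of almost all $\sigma \in G_\QQ^e$.
Naming the automorphisms changes the situation.
Cherlin and Jarden~\cite{CJ} (see also~\cite[Chapter~29]{FJ}) showed that the almost sure theory of $(\Kbar, \sigma)$ is undecidable if $K$ is an infinite finitely generated field and $e \ge 2$.
To our knowledge, the case $e = 1$ has remained open.

The known results on one automorphism point in both directions.
The theory of existentially closed difference fields is decidable~\cite{CH}, and so is that of the Witt vectors over $\overline{\FF}_p$ with the Frobenius automorphism~\cite{BMS}.
On the other hand, Zou~\cite{Zou} obtained undecidability for certain ultraproducts of finite difference fields, and Pogudin, Scanlon, and Wibmer~\cite{PSW} did so for several problems on difference equations in rings of sequences.
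None of these results applies to $(\Kbar, \sigma)$.

\begin{question}\label{q-main}
Let $K$ be an infinite finitely generated field and $e = 1$.
Is the almost sure theory of $(\Kbar, \sigma)$, or at least its existential part, decidable?
Is there even one $\sigma \in G_K$ of infinite order for which $(\Kbar, \sigma)$ is decidable?
\end{question}

Our two main theorems answer these questions in the negative.
The first has no exceptional set of automorphisms.

\begin{theorem}\label{thm-arith}
Let $(L, \sigma)$ be a periodic difference field.
Suppose that $\sigma$ has infinite order and that $L$ is not algebraic over a finite field.
Then $(\NN, +, \cdot)$ is interpretable in $(L, \sigma)$, by formulas without parameters that do not depend on $(L, \sigma)$.
If $L$ has characteristic zero, then $\ZZ$ is definable in $(L, \sigma)$.
\end{theorem}

The second concerns existential sentences.

\begin{theorem}\label{thm-H10}
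Let $K$ be an infinite finitely generated field.
Put $A = \ZZ$ if $K$ has characteristic zero, and $A = \FF_p[t]$ with $t \in K$ transcendental if $K$ has characteristic $p > 0$.
There are a set $\Omega \subset G_K$ of measure one and an algorithm that attaches to each polynomial $f$ over $\ZZ$, in any number of variables, a finite system $\Sigma_f$ of difference equations over $A$ with the following property.
For every $\sigma \in \Omega$, the system $\Sigma_f$ has a solution in $(\Kbar, \sigma)$ if and only if $f$ has an integer zero.
\end{theorem}

Since Hilbert's tenth problem is unsolvable~\cite{Mat}, we obtain the next corollary by using only the first coordinate of $\sigma \in G_K^e$.

\begin{corollary}\label{cor-almost}
Let $K$ and $A$ be as above and $e \ge 1$.
No algorithm decides whether an existential sentence with constants in $A$ holds in $(\Kbar, \sigma)$ for almost all $\sigma \in G_K^e$.
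\end{corollary}

\begin{remark}
Neither hypothesis of Theorem~\ref{thm-arith} can be dropped.
Indeed, $\mathbb{C}$ with complex conjugation is decidable, and so is $\overline{\FF}_p$ with $x \mapsto x^p$.
The set $\Omega$ is explicit; see Definition~\ref{def-rich}.
We do not know whether Theorem~\ref{thm-H10} extends to all $\sigma$ of infinite order.
\end{remark}

Theorems~\ref{thm-arith} and~\ref{thm-H10} are proved in Sections~\ref{sec-arith} and~\ref{sec-H10}, respectively.
Both proofs use Hilbert's Theorem~90 to express a condition on a norm or a trace of unbounded degree by a single formula.
In Section~\ref{sec-arith}, this lets us define the orbits of $\sigma$ and then all finite subsets of the fixed field.
Uniformly definable families of finite sets are a standard route to arithmetic, and a pseudofinite version is used in~\cite{Zou}.
In Section~\ref{sec-H10}, a computation of measures first shows that almost every fixed field has Kummer extensions of arbitrarily large degree.
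The case of characteristic zero is then short, and most of the section deals with positive characteristic.
Section~\ref{sec-cor} gives corollaries to Theorem~\ref{thm-arith}.

\section{Proof for the interpretability of arithmetic}\label{sec-arith}

\subsection{Review of periodic difference fields}

Let $(L, \sigma)$ be a periodic difference field.
Throughout the paper, $F$ is the fixed field of $\sigma$ and $F_n$ is that of $\sigma^n$.
By Artin's theorem, $F_n / F$ is cyclic of degree dividing $n$, with Galois group generated by $\sigma$.
An element $x$ whose orbit has length $n$ has degree $n$ over $F$, so that $F(x) = F_n$.
The orbit lengths are unbounded if and only if $\sigma$ has infinite order.

For $z \in F_n$, put $N_n(z) = \prod_{i = 0}^{n - 1} \sigma^i z \in F$.
Then $N_{n m}(z) = N_n(z)^m$.
We write $y \sim z$ if $y, z \in L^\times$ and $y / z = \sigma w / w$ for some $w \in L^\times$.
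This relation is existentially definable.

\begin{lemma}\label{lem-norm}
If $y, z \in F_n$ and $y \sim z$, then $N_n(y) / N_n(z)$ is a root of unity.
\end{lemma}

\begin{proof}
Write $y / z = \sigma w / w$ and choose $m$ with $w \in F_{n m}$.
Then $N_n(y / z)^m = N_{n m}(\sigma w / w) = 1$.
\end{proof}

\subsection{Defining orbits and simple extensions}

For the rest of this section, assume the hypotheses of Theorem~\ref{thm-arith}.
Since $L / F$ is algebraic, $F$ is not algebraic over a finite field.

\begin{lemma}\label{lem-orbit}
Two elements $x, y \in L$ lie in the same orbit if and only if $x - c \sim y - c$ for all $c \in F \smallsetminus \{x, y\}$.
\end{lemma}

\begin{proof}
If $y = \sigma^i x$ with $i \ge 0$, then $(y - c) / (x - c) = \sigma w / w$ for $w = \prod_{j = 0}^{i - 1} \sigma^j(x - c)$.

Conversely, choose $n$ with $x, y \in F_n$ and put
\[ P(T) = \prod_{i = 0}^{n - 1} (\sigma^i x - T), \qquad Q(T) = \prod_{i = 0}^{n - 1} (\sigma^i y - T). \]
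There is an infinite finitely generated subfield $F'$ of $F$ containing the coefficients of $P$ and $Q$.
By Lemma~\ref{lem-norm}, $P(c) / Q(c)$ is a root of unity in $F'$ for all $c \in F' \smallsetminus \{x, y\}$.
A finitely generated field has only finitely many roots of unity.
Thus $P / Q$ takes some value infinitely often and is constant.
Therefore $P$ and $Q$ have the same roots.
\end{proof}

\begin{lemma}\label{lem-simple}
The relation $y \in F(x)$ is defined by a formula without parameters that does not depend on $(L, \sigma)$.
\end{lemma}

\begin{proof}
Consider the following condition on $x, y, y' \in L$:
\begin{equation}\label{eq-pair}
    x + c y' \text{ lies in the orbit of } x + c y \text{ for all } c \in F.
\end{equation}
It is definable by Lemma~\ref{lem-orbit}.
We claim that it holds if and only if $\sigma^i x = x$ and $\sigma^i y = y'$ for some $i$.
Sufficiency is clear.
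For necessity, choose $n$ with $x, y \in F_n$.
Since $F$ is infinite, one residue $i$ modulo $n$ satisfies $x + c y' = \sigma^i x + c \sigma^i y$ for two distinct values of $c$.
This proves the claim.

Now $y \in F(x)$ if and only if every power of $\sigma$ fixing $x$ also fixes $y$.
By the claim, this says that $y' = y$ is the only solution of~\eqref{eq-pair}.
\end{proof}

\subsection{Finite sets and the completion of the proof}

For $x \in L \smallsetminus F$ and $y \in F(x)^\times$, put
\[ S(x, y) = \left\{c \in F \,\middle|\, \frac{y}{c - x} = \sigma w - w \text{ for some } w \in F(x)\right\}. \]
By Lemma~\ref{lem-simple}, this is a definable family of sets with a definable set of parameters.

\begin{proposition}\label{prop-finite}
The sets $S(x, y)$ are exactly the finite subsets of $F$.
\end{proposition}

\begin{proof}
Let $P$ be the minimal polynomial of $x$ over $F$ and $n$ its degree.
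For $y \in F(x)$, we have
\[ \sum_{i = 0}^{n - 1} \frac{\sigma^i y}{T - \sigma^i x} = \frac{A_y(T)}{P(T)} \]
with $A_y \in F[T]$ of degree less than $n$.
The map $y \mapsto A_y$ is $F$-linear, and it is injective because $A_y(x) = y P'(x)$ and $P$ is separable.
By comparing dimensions, it is a bijection onto the space of polynomials of degree less than $n$.

By the additive form of Hilbert's Theorem~90, $c \in S(x, y)$ if and only if $\Tr_{F(x) / F}(y / (c - x)) = 0$, that is, $A_y(c) = 0$.
Hence $S(x, y)$ is finite.
Conversely, let $S \subset F$ be finite.
Choose $x \notin F$ of degree greater than $\# S$, and $y$ with $A_y = \prod_{s \in S} (T - s)$.
Then $S(x, y) = S$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm-arith}}]
Proposition~\ref{prop-finite} allows us to quantify over the finite subsets of $F$.
Given two such sets $S$ and $S'$, call $c \in F$ \textit{separating} if $(s, s') \mapsto s + c s'$ is injective on $S \times S'$.
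All but finitely many $c$ are separating.
For such $c$, the subsets of $S \times S'$ correspond definably to those of the finite set $S + c S'$.
Hence the existence of a bijection between $S$ and $S'$ is a definable equivalence relation, and its classes are identified with $\NN$ by cardinality.
Addition is given by the union of disjoint representatives, and multiplication by $S + c S'$ with $c$ separating.

In characteristic zero, an element $m \in F$ lies in $\NN$ if and only if some finite set $S \subset F$ contains $0$ and satisfies $s + 1 \in S$ for all $s \in S \smallsetminus \{m\}$.
Thus $\ZZ$ is definable.
\end{proof}

\section{Proof for the unsolvability of difference equations}\label{sec-H10}

We call a relation \textit{diophantine} if it is defined by an existential formula.
In a field, an inequation can be replaced by an equation in one more unknown, and a disjunction by taking products.
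So it suffices to construct an existential sentence in place of $\Sigma_f$.

\subsection{Reduction step}

In characteristic $p > 0$, we write $\FF$ for the algebraic closure of $\FF_p$ in $L$ and put $k = F \cap \FF$.

\begin{definition}\label{def-rich}
Let $(L, \sigma)$ be a periodic difference field with $L$ algebraically closed.
We say that $\sigma$ is \textit{rich} in the following cases:
\begin{itemize}
    \item $L$ has characteristic zero, and infinitely many $\zeta \in F$ are of the form $\sigma u / u$ with $u \in L^\times$;
    \item $L$ has positive characteristic, and $k$ is infinite and has an extension of every finite degree.
\end{itemize}
Let $\Omega$ be the set of $\sigma \in G_K$ that are rich as automorphisms of $\Kbar$.
\end{definition}

The use of the Borel--Cantelli lemma for roots of unity in fixed fields goes back to Jarden~\cite{Jarden}.
In characteristic zero we need a Kummer-theoretic form of this argument, which is a simple case of the one used by Asayama~\cite[Section~2]{Asayama}.

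\begin{proposition}\label{prop-measure}
If $K$ is finitely generated, then $\Omega$ has measure one.
\end{proposition}

\begin{proof}
Let $K_0$ be the prime field of $K$.
An element of $G_K$ is rich if its image in $G_{K_0}$ is rich.
The homomorphism $G_K \to G_{K_0}$ has open image, so the preimage of a null set is null.
Hence we may assume that $K = K_0$.

Let $K = \QQ$, and let $\zeta_m$ denote a primitive $m$-th root of unity.
For odd $m$, the polynomial $X^m - 2$ is Eisenstein at the primes of $\QQ(\zeta_m)$ above $2$.
Thus the fields $\QQ(\zeta_\ell, \sqrt[\ell]{2})$, for odd prime numbers $\ell$, have degree $\ell (\ell - 1)$ and are linearly disjoint.
The sets
\[ T_\ell = \{\sigma \in G_\QQ \mid \sigma \text{ fixes } \zeta_\ell \text{ and moves } \sqrt[\ell]{2}\} \]
are therefore independent, and $T_\ell$ has measure $1 / \ell$.
Since $\sum_\ell 1 / \ell$ diverges, almost every $\sigma$ lies in infinitely many $T_\ell$.
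Such a $\sigma$ is rich.

Let $K = \FF_p$, and let $\sigma$ correspond to $s = (s_\ell) \in \widehat{\ZZ} = \prod_\ell \ZZ_\ell$.
We have $\FF_{p^\ell} \subset k$ if and only if $\ell$ divides $s_\ell$.
These events are independent of measure $1 / \ell$, so $k$ is almost surely infinite.
Moreover, almost surely all $s_\ell$ are nonzero, and then $G_k = s \widehat{\ZZ} \cong \widehat{\ZZ}$.
\end{proof}

From now on, $L$ is algebraically closed and $\sigma$ is rich.

\subsection{The case of characteristic zero}

\begin{proposition}\label{prop-zero}
If $L$ has characteristic zero, then $\ZZ$ is defined in $(L, \sigma)$ by an existential formula without parameters that does not depend on $(L, \sigma)$.
\end{proposition}

\begin{proof}
Since $\sigma$ acts semisimply on each $F_n$, we have
\begin{equation}\label{eq-split}
    L = \ker(\sigma - \lambda) \oplus (\sigma - \lambda) L \qquad (\lambda \in F).
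\end{equation}
Let $u \in L \smallsetminus \{0, 1\}$ satisfy $\zeta = \sigma u / u \in F$.
Let $D(u)$ be the set of $r \in F$ for which there are $\lambda \in F$ and $v \in L^\times$ with
\[ \sigma v = \lambda v, \qquad \frac{1}{1 - u} - v \in (\sigma - \lambda) L, \qquad \frac{u}{(1 - u)^2} - r v \in (\sigma - \lambda) L. \]
This is a diophantine condition on $(u, r)$.

As the orbit of $u$ is finite, $\zeta$ has finite order $n$, and $a = u^n \in F$.
If $a = 1$, then $u$ is a power of $\zeta$ and lies in $F$, which gives $n = 1$ and $u = 1$.
So $a \neq 1$.
The identity $1 / (1 - X) = \sum_{j = 0}^{n - 1} X^j / (1 - X^n)$ and its derivative give
\[ \frac{1}{1 - u} = \sum_{j = 0}^{n - 1} \frac{u^j}{1 - a}, \qquad \frac{u}{(1 - u)^2} = \sum_{j = 0}^{n - 1} \left(j + \frac{n a}{1 - a}\right) \frac{u^j}{1 - a}. \]
The $u^j$ are eigenvectors with the distinct eigenvalues $\zeta^j$.
By~\eqref{eq-split}, the possible pairs $(\lambda, v)$ are exactly the pairs $(\zeta^j, u^j / (1 - a))$, and
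\[ D(u) = \frac{n a}{1 - a} + \{0, 1, \ldots, n - 1\}. \]
Since $\sigma$ is rich, $n$ can be arbitrarily large.
Hence $\ZZ$ is the set of differences $r - r'$ with $r, r' \in D(u)$ for some $u$.
\end{proof}

Propositions~\ref{prop-measure} and~\ref{prop-zero} prove Theorem~\ref{thm-H10} in characteristic zero.

\subsection{Overview of the case of positive characteristic}

For the rest of this section, $L$ has characteristic $p > 0$ and $t \in F$ is transcendental over $\FF_p$.
The decomposition~\eqref{eq-split} now fails, and we work with the relation $\sim$ instead.
We first define infinitely many powers of the Frobenius map.
We then define the action of many quaternions of norm one on a supersingular elliptic curve.
A power of Frobenius minus one clears their denominators, and the resulting traces fill arbitrarily long arithmetic progressions.

Three general devices are borrowed from work on function fields.
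These are Denef's use of endomorphisms of elliptic curves~\cite{Denef}, Pheidas's use of powers of Frobenius~\cite{Pheidas}, and the use of two independent points by Kim and Roush~\cite{KR}.
Their diophantine definitions are not available here, since $L$ is algebraically closed.

Fix a supersingular elliptic curve $E$ over $\FF_p$ in Weierstrass form, with Frobenius endomorphism $\pi$.
We use the following standard facts (see~\cite[Chapter~42]{Voight}).
The ring $\OO = \End(E_\FF)$ is a maximal order in the quaternion algebra $\BB$ over $\QQ$ ramified exactly at $p$ and $\infty$, and the degree is the reduced norm.
Some power of $\pi$ is an integer.
The torsion subgroup of $E(L)$ is $E(\FF)$, and it has no point of order $p$.

We call the points of $E(\FF)$ \textit{constant} and write $\equiv$ for congruence modulo constant points.
The group $E(L) / E(\FF)$ is a left vector space over $\BB$.
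Since $k$ has an extension of every degree, each prime has finite exponent in the supernatural number $[k : \FF_p]$.
Since $k$ is infinite, it follows that $\FF_{p^r} \subset k$ for infinitely many prime numbers $r$.

\begin{lemma}\label{lem-basic}
The following statements hold.
\begin{enumerate}[\textup{(\arabic{enumi})}]
    \item For $y, z \in F_n^\times$, we have $y \sim z$ if and only if $N_n(y) / N_n(z) \in \FF^\times$.
    \item The maps $w \mapsto \sigma w / w$ on $\FF^\times$ and $\sigma - 1$ on $E(\FF)$ are surjective.
    \item The sets $k$ and $\CC = \{C \in E(\FF) \mid \sigma C - C \in E(k)\}$ are diophantine. So is the relation $\equiv$ on $E(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Necessity is Lemma~\ref{lem-norm}.
If $N_n(y / z)$ has finite order $m$, then $N_{n m}(y / z) = 1$.
Since $k$ has an extension of degree $n m$, we have $[F_{n m} : F] = n m$, and Hilbert's Theorem~90 gives $y \sim z$.

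(2) Let $\ell \neq p$ be a prime number.
The $\ell$-primary part of either group is isomorphic to $\QQ_\ell / \ZZ_\ell$ or $(\QQ_\ell / \ZZ_\ell)^2$.
Its elements are defined over the $\ZZ_\ell$-extension of a finite field, and this extension meets $k$ in a finite field.
So the map has finite kernel on the $\ell$-primary part, and is therefore surjective on it.

(3) By (1), $k^\times = \{z \in F \mid z \sim 1\}$.
This handles $k$, and hence $\equiv$ on $E(F)$.
We claim that
\[ \CC = \{C \in (\sigma - 1) E(L) \mid (\sigma - 1)^2 C = 0\}. \]
The inclusion from left to right follows from (2).
Conversely, suppose that $C = (\sigma - 1) C'$ and that $P = (\sigma - 1) C$ is fixed by $\sigma$.
Choose $n \ge 1$ with $\sigma^n C' = C'$.
From $\sigma^i C = C + i P$ we obtain $n P = 0$ and $0 = \sum_{i = 0}^{n - 1} \sigma^i C = n C + \binom{n}{2} P$.
Thus $C$ is a torsion point, and $C \in \CC$.
\end{proof}

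We now fix the following data, independently of $\sigma$.
\begin{itemize}
    \item An element $c_0 \in \FF^\times$ with $c_0^4 \neq 1$.
    \item A positive integer $h$ prime to $p$ such that every element of $\BB$ integral over $\ZZ$ is conjugate to an element of $h^{-1} \OO$.
    It exists because $\BB$ has finitely many conjugacy classes of maximal orders, and all maximal orders have the same completion at $p$.
    \item A prime number $\ell \ge 5$ not dividing $p h$.
    \item A power $q_0$ of $p$ such that $c_0 \in \FF_{q_0}$ and the $q_0$-th power Frobenius of $E$ is an integer $b > 1$ with $h \ell \mid b - 1$.
    Then $E(\FF_{q_0^r}) = E[b^r - 1]$ for all $r \ge 1$, and all elements of $\OO$ and of $E[\ell]$ are defined over $\FF_{q_0}$.
    \item For each nonzero $T \in E[\ell]$, a function $f_T \in \FF_{q_0}(E)$ with divisor $\ell (T) - \ell (0)$.
    \item Elements $\theta_1, \theta_2 \in \OO$ generating the $\QQ$-algebra $\BB$.
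    \item Points $R_0, S_0$ of $E$, algebraic over $\FF_p(t)$, that are linearly independent over $\BB$ modulo constants.
    They exist because $E$ has infinite rank over the algebraic closure of $\FF_p(t)$~\cite[Theorem~10.1]{FreyJ}.
\end{itemize}
Let $M \subset L$ be a finite normal extension of $\FF_p(t)$ that contains $\FF_{q_0^2}$ and over which $R_0$ and $S_0$ are defined.
\emph{Until the last paragraph of this section, we assume that $\sigma$ fixes $M$ pointwise, and we allow parameters from $M$.}
None of our formulas will depend on $\sigma$.

\subsection{Defining powers of Frobenius}

We use the identity $(c - x)^{q + 1} = (c - x)(c - x^q)$ for $c \in \FF_q$, familiar from B\"uchi's problem in positive characteristic (see~\cite{PPV}).
Let $\Psi(x, u)$ be the diophantine relation stating that $x \in F^\times$, $u \in L \smallsetminus F$, $\sigma u / u \in F$, and
\[ (c - u) \left(c - \frac{x}{u}\right) \sim c^2 - x \qquad \text{for } c \in \{1, c_0, c_0^2\}. \]
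Suppose that the first three conditions hold.
Let $n \ge 2$ be the order of the root of unity $\sigma u / u$, so that $p \nmid n$, and put $U = u^n$.
By Lemma~\ref{lem-basic}~(1), the displayed condition is equivalent to
\begin{equation}\label{eq-psi}
    (c^n - U) \left(c^n - \frac{x^n}{U}\right) = \lambda_c (c^2 - x)^n \quad \text{with } \lambda_c \in k^\times, \qquad c \in \{1, c_0, c_0^2\}.
\end{equation}

\begin{lemma}\label{lem-psi}
Suppose that $\Psi(x, u)$ holds.
If $x \in k$, then $u \in \FF$.
If $x \notin k$, then $n = q + 1$ with $q = p^j$ for some $j \ge 0$, and $U \in \{x, x^q\}$.
\end{lemma}

\begin{proof}
Expanding~\eqref{eq-psi}, we obtain
\begin{equation}\label{eq-sum}
    U + \frac{x^n}{U} = c^n + c^{-n} x^n - \lambda_c c^{-n} (c^2 - x)^n.
\end{equation}
If $x \in k$, this shows that $U \in \FF$.
Let $x \notin k$.
Then $x$ is transcendental over $\FF$, and the right hand side of~\eqref{eq-sum} is a polynomial in $x$ that does not depend on $c$.
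Comparing the coefficients of $x^i$ gives
\[ \lambda_c c^{n - 2 i} = \lambda_1 \qquad \text{whenever } 0 < i < n \text{ and } p \nmid \binom{n}{i}. \]
The value $i = 1$ is allowed.
Hence $\lambda_c = \lambda_1 c^{2 - n}$, and $c_0^{2 (i - 1)} = 1$ for every allowed $i$.

Suppose that $n - 1$ is not of the form $p^j$.
Choose $a$ such that the digit of $p^a$ in the base $p$ expansion of $n - 1$ is nonzero, and put $i = 1 + p^a < n$.
Since $p \nmid n$, no carry occurs in passing from $n - 1$ to $n$.
Thus each digit of $i$ is at most the corresponding digit of $n$, and $i$ is allowed by Lucas's theorem.
This gives $c_0^{2 p^a} = 1$, so $c_0^2 = 1$, a contradiction.
Therefore $n = q + 1$ with $q = p^j$.

The value $i = q$ is allowed, so $c = c_0^2$ satisfies $c^{q - 1} = 1$.
For this $c$, we have $c^n = c^2 \neq 1$ and $\lambda_c = \lambda_1$.
As $(-1)^{q + 1} = 1$ in $\FF$, the coefficient of $x^n$ gives $c^{-2} (1 - \lambda_1) = 1 - \lambda_1$, whence $\lambda_1 = 1$.
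Now~\eqref{eq-sum} for $c = 1$ reads $U + x^{q + 1} / U = x + x^q$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop-frob}
There is a diophantine relation $\Fr(x, y)$ on $F$ with the following properties for all $x \in F \smallsetminus k$.
\begin{enumerate}[\textup{(\arabic{enumi})}]
    \item If $\Fr(x, y)$ holds, then $y = x^{p^j}$ for some $j \in \ZZ$.
    \item If $q$ is a power of $p$ with $c_0 \in \FF_q$ and $\FF_{q^2} \subset k$, then $\Fr(x, x^q)$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Fr_0(x, y)$ state that $\Psi(\lambda x, u)$ and $\Psi(\lambda' y, u)$ hold for some $u \in L$ and $\lambda, \lambda' \in k^\times$.
Let $\Fr(x, y)$ be the conjunction of $\Fr_0(x, y)$ and $\Fr_0(x + 1, y + 1)$.

(1) Suppose that $\Fr_0(x, y)$ holds.
Lemma~\ref{lem-psi} shows first that $u \notin \FF$, then that $y \notin k$, and finally that the sets $\{\lambda x, (\lambda x)^q\}$ and $\{\lambda' y, (\lambda' y)^q\}$ meet.
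Thus $y = \kappa x^{p^i}$ with $\kappa \in k^\times$ and $i \in \ZZ$.
In the same way, $\Fr_0(x + 1, y + 1)$ gives $y + 1 = \kappa' (x^{p^j} + 1)$ with $\kappa' \in k^\times$ and $j \in \ZZ$.
Since $x$ is transcendental over $\FF$, we obtain $i = j$ and $\kappa = \kappa' = 1$.

(2) It suffices to prove $\Fr_0(x, x^q)$ for all $x \in F \smallsetminus k$.
Choose $w \in L$ with $w^{q + 1} = x$.
Then $\sigma w / w$ is a $(q + 1)$-th root of unity, and all such roots lie in $k$.
By Lemma~\ref{lem-basic}~(2), there is $\omega \in \FF^\times$ such that $\sigma(\omega w) / (\omega w)$ has order exactly $q + 1$.
Then $(\sigma \omega / \omega)^{q + 1} = 1$, so $\lambda = \omega^{q + 1} \in k^\times$.
Put $z = \lambda x$ and $u = (\omega w)^q$.
For this $u$, we have $n = q + 1$ and $U = z^q$.
For $c \in \FF_q$, we have $c^n = c^2$ and
\[ (c^2 - z^q)(c^2 - z) = (c^2 - z)^n, \qquad (c^2 - z^q)(c^2 - z^{q^2}) = (c^2 - z^q)^n. \]
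These are the equations~\eqref{eq-psi} for $\Psi(z, u)$ and $\Psi(z^q, u)$, with $\lambda_c = 1$.
Since $z^q = \lambda^q x^q$, the assertion follows.
\end{proof}

\subsection{Defining quaternions of norm one}

Let $Q \in E(L)$ be a nonconstant point such that $P = \sigma Q - Q$ lies in $E(k)$.
Let $n$ be the order of $P$, and let $\varphi: E \to E'$ be a separable isogeny over $\FF$ with kernel $\langle P \rangle$.
Then
\begin{equation}\label{eq-pushforward}
    N_n(f_T(Q)) = \prod_{i = 0}^{n - 1} f_T(Q + i P) = f_T^\varphi(\varphi Q),
\end{equation}
where $f_T^\varphi \in \FF(E')$ is the norm of $f_T$ along $\varphi$.
Its divisor is $\ell (\varphi T) - \ell (0)$.

\begin{lemma}\label{lem-generate}
For any positive integer $m$ prime to $p$, the functions $(f_T^\varphi)^m$ with $T \in E[\ell] \smallsetminus \{0\}$ generate the field $\FF(E')$ over $\FF$.
\end{lemma}

\begin{proof}
Since $\ker \varphi$ is cyclic, $\varphi(E[\ell])$ has at least $\ell$ elements.
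In particular, the functions are not all constant.
The field they generate corresponds to a finite morphism $E' \to Z$ of smooth projective curves, say of degree $d$.
If $\varphi T \neq 0$, then the divisor $\ell m (\varphi T) - \ell m (0)$ is a pullback from $Z$.
Hence the morphism is totally ramified at every point of $\varphi(E[\ell])$, and $d$ divides $\ell m$.
In particular, the morphism is separable.
The Riemann--Hurwitz formula gives $0 \ge -2 d + \ell (d - 1)$.
Since $\ell \ge 5$, we obtain $d = 1$.
\end{proof}

Let $\Gamma(Q, \tilde{Q})$ state that $Q, \tilde{Q} \in E(L) \smallsetminus E[\ell]$, that $\sigma Q - Q$ and $\sigma \tilde{Q} - \tilde{Q}$ lie in $E(k)$, and that some $g \in \Aut(E[\ell])$ satisfies
\[ f_T(Q) \sim f_{g T}(\tilde{Q}) \qquad \text{for all } T \in E[\ell] \smallsetminus \{0\}. \]
There are finitely many $g$ and $T$, so $\Gamma$ is diophantine.

\begin{proposition}\label{prop-sound}
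Suppose that $\Gamma(Q, \tilde{Q})$ holds and that $Q$ is nonconstant.
Let $\psi: E \to \tilde{E}$ be the quotient by the group generated by $\sigma \tilde{Q} - \tilde{Q}$.
Then $\tilde{Q}$ is nonconstant, and $\psi \tilde{Q} - \theta Q \in \tilde{E}(\FF)$ for some isogeny $\theta: E \to \tilde{E}$.
\end{proposition}

\begin{proof}
Keep the notation above, and let $m$ be the degree of $\psi$.
Both $n$ and $m$ are prime to $p$.
Applying $N_{n m}$ and using Lemma~\ref{lem-norm} and~\eqref{eq-pushforward}, we find
\[ f_T^\varphi(\varphi Q)^m \in \FF^\times \cdot N_m(f_{g T}(\tilde{Q}))^n \qquad \text{for all } T. \]
By Lemma~\ref{lem-generate}, the elements on the left generate the subfield $\FF(\varphi Q) \neq \FF$ of $L$.
Hence $\tilde{Q}$ is nonconstant.
Then~\eqref{eq-pushforward} and Lemma~\ref{lem-generate} apply to $\tilde{Q}$ as well, and give $\FF(\varphi Q) = \FF(\psi \tilde{Q})$.
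So there is an isomorphism of curves $E' \to \tilde{E}$ over $\FF$ sending $\varphi Q$ to $\psi \tilde{Q}$.
It is an isomorphism $\iota$ of elliptic curves followed by a translation by a point of $\tilde{E}(\FF)$.
We take $\theta = \iota \varphi$.
\end{proof}

\begin{proposition}\label{prop-complete}
Let $N$ be a positive integer prime to $p \ell$ with $E[N] \subset E(k)$, and let $\gamma \in N^{-1} \OO$ have reduced norm one.
For every nonconstant $R \in E(F)$, there are points $Q \equiv R$ and $\tilde{Q} \equiv \gamma R$ such that $\Gamma(Q, \tilde{Q})$ holds and $\sigma \tilde{Q} - \tilde{Q} \in E[N]$.
\end{proposition}

\begin{proof}
Let $n$ be the least positive integer with $\delta = n \gamma \in \OO$.
Then $n$ divides $N$, and $\delta$ is separable of degree $n^2$.
Its kernel is cyclic, since otherwise $\delta$ would be divisible in $\OO$ by a prime factor of $n$.
Let $\alpha: E \to E'$ be the quotient by the group $\ker \delta \cap E[n]$, which is cyclic of order $n$.
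Writing a hat for the dual isogeny, we have $\delta = \hat{\beta} \alpha$ for an isogeny $\beta: E \to E'$ of degree $n$.
The kernel of $\hat{\beta}$ is cyclic, and hence so is that of $\beta$.
Both $\alpha$ and $\beta$ are defined over $k$, and $\gamma = \beta^{-1} \alpha$.

We claim that the homomorphism
\[ (\hat{\alpha}, \hat{\beta}): E'[n] \to \ker \alpha \times \ker \beta \]
is bijective.
An element of $\ker \hat{\alpha}$ has the form $\alpha X$ with $X \in E[n]$.
If $\hat{\beta}$ also kills it, then $X \in \ker \delta \cap E[n]$, so $\alpha X = 0$.
Thus the map is injective, and both groups have order $n^2$.

Choose $R_1 \in E(L)$ with $\beta R_1 = \alpha R$.
Then $P_1 = \sigma R_1 - R_1$ lies in $\ker \beta$.
Let $P$ and $\tilde{P}$ be generators of $\ker \alpha$ and $\ker \beta$.
By the claim, there is $Y \in E'[n]$ with $\hat{\alpha} Y = P$ and $\hat{\beta} Y = \tilde{P} - P_1$.
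By Lemma~\ref{lem-basic}~(2) and the surjectivity of $\alpha$ on $\FF$-points, there is $Z \in E'(\FF)$ with $\sigma Z - Z = Y$.
Put
\[ Q = R + \hat{\alpha} Z, \qquad \tilde{Q} = R_1 + \hat{\beta} Z. \]
Then $\sigma Q - Q = P$, $\sigma \tilde{Q} - \tilde{Q} = \tilde{P}$, and $\alpha Q = \alpha R + n Z = \beta \tilde{Q}$.
In particular, $\tilde{Q} \equiv \gamma R$.

Since $\ell \nmid n$, there is $g \in \Aut(E[\ell])$ with $\beta g T = \alpha T$ for all $T$.
The functions $f_T^\alpha$ and $f_{g T}^\beta$ on $E'$ then have the same divisor.
By~\eqref{eq-pushforward}, the quotient $N_n(f_T(Q)) / N_n(f_{g T}(\tilde{Q}))$ lies in $\FF^\times$.
Lemma~\ref{lem-basic}~(1) now gives $\Gamma(Q, \tilde{Q})$.
\end{proof}

\subsection{Defining integer multiples}

Put $D = p (b - 1)$.

\begin{proposition}\label{prop-multiples}
There is a diophantine relation $\Lambda(R, R')$ on $E(F)$ with the following properties for all nonconstant $R$.
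\begin{enumerate}[\textup{(\arabic{enumi})}]
    \item If $\Lambda(R, R')$ holds, then $R' \equiv \gamma R$ for some $\gamma \in \OO[1 / D]$.
    \item If $R' \equiv m R$ for some $m \in \ZZ$, then $\Lambda(R, R')$ holds.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $x(\cdot)$ for the first Weierstrass coordinate of a nonzero point.
Let $\Lambda_0(R, R')$ state that there are $\tilde{R}, R^* \in E(F)$ and $C, \tilde{C} \in \CC$ such that, with $\tilde{P} = \sigma \tilde{C} - \tilde{C}$, we have:
\begin{enumerate}[(a)]
    \item $\Gamma(R + C, \tilde{R} + \tilde{C})$;
    \item $\Fr(x(\tilde{R}), x(R^*))$ and $\Fr(x(\tilde{R} + \tilde{P}), x(R^* + \tilde{P}))$, all four points being nonzero;
    \item $R' \equiv R^* - \tilde{R}$.
\end{enumerate}
Let $\Lambda(R, R')$ state that $D R' \equiv R_1 + R_2 + R_3 + R_4$ for some $R_i \in E(F)$ satisfying $\Lambda_0(R, R_i)$.

(1) It suffices to show that $\Lambda_0(R, R')$ implies $R' \equiv \gamma R$ with $\gamma \in \OO[1 / p]$.
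By (a) and Proposition~\ref{prop-sound}, the point $\tilde{R}$ is nonconstant and $\psi \tilde{R} - \theta R$ is constant.
Here $\psi: E \to \tilde{E}$ is the quotient by $\langle \tilde{P} \rangle$ and $\theta: E \to \tilde{E}$ is an isogeny.

The map $\pi$ is bijective on $E(L)$.
By (b) and Proposition~\ref{prop-frob}~(1), there are $\eta, \eta' \in \{\pm \pi^j \mid j \in \ZZ\}$ with
\[ R^* = \eta \tilde{R}, \qquad R^* + \tilde{P} = \eta' (\tilde{R} + \tilde{P}). \]
Reducing modulo constants shows that $\eta = \eta'$.
Subtracting the two equations then gives $\eta \tilde{P} = \tilde{P}$.
Choose $j \ge 0$ with $\varepsilon = \pi^j (\eta - 1) \in \OO$.
Since $\varepsilon$ kills $\tilde{P}$, it factors as $\varepsilon' \psi$ with a homomorphism $\varepsilon': \tilde{E} \to E$.
By (c), we have
\[ \pi^j R' \equiv \varepsilon \tilde{R} \equiv \varepsilon' \theta R. \]
As $\varepsilon' \theta \in \OO$ and $\pi^{-1} \in \OO[1 / p]$, the assertion follows.

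(2) There are arbitrarily large prime numbers $r \neq \ell$ such that $q = q_0^r$ satisfies $\FF_{q^2} \subset k$.
Indeed, $k$ contains $\FF_{q_0^2}$, and it contains $\FF_{p^r}$ for infinitely many prime numbers $r$.
Choose such an $r$ so large that
\[ n = \frac{b^r - 1}{b - 1} \ge p (|m| + 1). \]
The integer $n$ is congruent to $r$ modulo $\ell$, and $h n$ divides $b^r - 1$.
Thus $h n$ is prime to $p \ell$, and $E[h n] \subset E(\FF_q) \subset E(k)$.

We claim that, for every $\delta \in h^{-1} \OO$ of reduced norm $n^2$, some point $R_\delta \in E(F)$ satisfies $\Lambda_0(R, R_\delta)$ and $R_\delta \equiv (b - 1) \delta R$.
Apply Proposition~\ref{prop-complete} with $N = h n$ and $\gamma = \delta / n$ to obtain $Q$ and $\tilde{Q}$.
Put $C = Q - R \in \CC$ and $\tilde{P} = \sigma \tilde{Q} - \tilde{Q} \in E(\FF_q)$.
By Lemma~\ref{lem-basic}~(2), there is $\tilde{C} \in \CC$ with $\sigma \tilde{C} - \tilde{C} = \tilde{P}$.
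Put $\tilde{R} = \tilde{Q} - \tilde{C} \in E(F)$ and $R^* = b^r \tilde{R}$.
Condition (a) holds by construction.
The $q$-th power Frobenius is $b^r$ and fixes $\tilde{P}$, so (b) holds by Proposition~\ref{prop-frob}~(2).
Hence
\[ R_\delta = R^* - \tilde{R} \equiv (b^r - 1) \gamma R \equiv (b - 1) \delta R \]
is as claimed.

It remains to choose the elements $\delta$.
An element of order $p + 1$ in $\FF_{p^2}^\times$ has norm one and is not in $\FF_p$.
So there is an integer $a_0$ such that $X^2 - a_0 X + 1$ is irreducible modulo $p$.
Let $a'$ be the least nonnegative residue of $a_0 n$ modulo $p$, and put $a = a' + p m$.
The polynomials $X^2 - a X + n^2$ and $X^2 - a' X + n^2$ are irreducible modulo $p$, and they have negative discriminant since $|a|, |a'| \le n$.
Neither $p$ nor $\infty$ splits in the quadratic fields they define, so these fields embed in $\BB$.
By the choice of $h$, the two polynomials have roots $\delta$ and $\delta'$ in $h^{-1} \OO$.
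The four elements
\[ \delta, \qquad a - \delta, \qquad -\delta', \qquad \delta' - a' \]
lie in $h^{-1} \OO$, have reduced norm $n^2$, and sum to $p m$.
The four points given by the claim therefore have sum congruent to $(b - 1) p m R \equiv D R'$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\textup{\ref{thm-H10}} (for positive characteristic)]
Call a pair $(X, Y) \in E(F)^2$ \textit{admissible} if
\[ \Lambda(R_0, X), \qquad \Lambda(S_0, Y), \qquad \Lambda(R_0 + \theta S_0, X + \theta Y) \quad \text{for } \theta \in \{1, \theta_1, \theta_2\}. \]
For such a pair, Proposition~\ref{prop-multiples}~(1) gives $X \equiv \gamma R_0$ and $Y \equiv \gamma' S_0$ with $\gamma, \gamma' \in \OO[1 / D]$.
By the independence of $R_0$ and $S_0$, the remaining conditions give $\gamma \theta = \theta \gamma'$ for the three values of $\theta$.
Hence $\gamma = \gamma'$ is central and lies in $\ZZ[1 / D]$.
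We call it the \textit{value} of the pair.
By Proposition~\ref{prop-multiples}~(2), the pair $(m R_0, m S_0)$ is admissible with value $m$ for every $m \in \ZZ$.

Let $(X_i, Y_i)$ be admissible pairs with values $a_i$, for $i = 1, 2, 3$.
The equations $a_1 = 1$ and $a_1 + a_2 = a_3$ are equivalent to $X_1 \equiv R_0$ and $X_1 + X_2 \equiv X_3$, respectively.
For multiplication, consider the condition
\[ \Lambda(X_2 + S_0, X_3 + Y_1). \]
It implies that $a_3 R_0 + a_1 S_0 \equiv \gamma (a_2 R_0 + S_0)$ for some $\gamma \in \BB$, and hence that $a_3 = a_1 a_2$.
Conversely, it holds if $a_1 \in \ZZ$ and $a_3 = a_1 a_2$.
We can therefore translate any finite system of polynomial equations over $\ZZ$ into an existential sentence.
This sentence is true if the system is solvable in $\ZZ$, and false if the system is not solvable in $\ZZ[1 / D]$.

To close the gap between these two rings, we use the theorem, going back to J.~Robinson~\cite{Robinson}, that the rational numbers integral at a given prime form a diophantine subset of $\QQ$ (see~\cite[Chapter~4]{Shlapentokh}).
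Adjoin to $f = 0$ equations which express, over $\QQ$, that each variable of $f$ is integral at each prime factor of $D$.
Write each auxiliary variable as $z_0 / (1 + z_1^2 + \cdots + z_4^2)$ and clear denominators.
If $f$ has an integer zero, then the new system is solvable in $\ZZ$ by the four-square theorem.
Conversely, any solution of the new system in $\ZZ[1 / D]$ gives an integer zero of $f$.
Its translation $\Theta_f(\mathbf{m})$ thus holds in $(L, \sigma)$ if and only if $f$ has an integer zero.
Here $\mathbf{m}$ is a fixed tuple of parameters from $M$, and $\Theta_f$ is computable from $f$.

Finally, we remove the assumption that $\sigma$ fixes $M$, together with the parameters.
Let $L = \Kbar$, let $\sigma \in \Omega$, and let $\nu$ be the order of $\Aut(M / \FF_p(t))$.
Then $\sigma^\nu$ is rich and fixes $M$ pointwise.
Any conjugate of $\mathbf{m}$ over $\FF_p(t)$ has the form $\tau \mathbf{m}$ with $\tau \in \Aut(L / \FF_p(t))$.
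The automorphism $\tau^{-1} \sigma^\nu \tau$ has finite orbits, fixes $M$ pointwise, and agrees with $\sigma^\nu$ on $\FF$.
So the preceding result applies to it.
By transport of structure, $\Theta_f(\tau \mathbf{m})$ holds in $(L, \sigma^\nu)$ if and only if $f$ has an integer zero.
Now replace $\sigma$ by $\sigma^\nu$ in $\Theta_f$, and replace $\mathbf{m}$ by existentially quantified variables, subject to finitely many equations over $\FF_p[t]$ whose solutions are the conjugates of $\mathbf{m}$.
This gives the required system $\Sigma_f$, and $\Omega$ has measure one by Proposition~\ref{prop-measure}.
\end{proof}

\section{Corollaries to Theorem~\ref{thm-arith}}\label{sec-cor}

\subsection{Classification of the decidable Galois automorphisms}

\begin{corollary}\label{cor-class}
Let $K$ be a field that is not algebraic over a finite field, and let $\sigma \in G_K$.
The theory of $(\Kbar, \sigma)$, without constants from $K$, is decidable if and only if $\sigma^2 = 1$.
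\end{corollary}

\begin{proof}
If $\sigma$ has infinite order, then Theorem~\ref{thm-arith} applies.
If it has finite order, then the Artin--Schreier theorem shows that either $\sigma = 1$, or $\sigma^2 = 1$ and the fixed field is real closed.
In these cases, $(\Kbar, \sigma)$ is interpretable without parameters in an algebraically closed or a real closed field, and is decidable by Tarski's theorems.
\end{proof}

The interpretation in Theorem~\ref{thm-arith} is uniform, and rich automorphisms have infinite order.
Hence, for an infinite finitely generated field $K$ and $e = 1$, true arithmetic reduces to the almost sure theory of $(\Kbar, \sigma)$ even when no constants from $K$ are allowed.
Comparing Corollary~\ref{cor-class} with Theorem~\ref{thm-H10} leaves the following question.

\begin{question}
Let $K$ be a global field.
Is the existential theory of $(\Kbar, \sigma)$, with constants from $K$, undecidable for every $\sigma \in G_K$ of infinite order?
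\end{question}

\subsection{Application to the unramified Frobenius}

Theorem~\ref{thm-arith} does not require $L$ to be algebraically closed.
Let $\QQ_p^{\mathrm{ur}}$ be the maximal unramified algebraic extension of $\QQ_p$, and let $\phi$ be its Frobenius automorphism.

\begin{corollary}
The ring $\ZZ$ is definable in $(\QQ_p^{\mathrm{ur}}, \phi)$ by a formula that does not depend on $p$.
In particular, this difference field is undecidable.
\end{corollary}

\begin{proof}
The automorphism $\phi$ has infinite order, and all its orbits are finite.
\end{proof}

In contrast, the completion of $(\QQ_p^{\mathrm{ur}}, \phi)$ is decidable by the theorem of B\'elair, Macintyre, and Scanlon~\cite{BMS}.

\begin{thebibliography}{PSW20}

\bibitem[Asa26]{Asayama}
T.~Asayama, \emph{Kummer-faithful fields with finitely generated absolute Galois group}, preprint, 2026, arXiv:2601.10298.

\bibitem[BMS07]{BMS}
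L.~B\'elair, A.~Macintyre, and T.~Scanlon, \emph{Model theory of the Frobenius on the Witt vectors}, Amer. J. Math. \textbf{129} (2007), 665--721.

\bibitem[CH99]{CH}
Z.~Chatzidakis and E.~Hrushovski, \emph{Model theory of difference fields}, Trans. Amer. Math. Soc. \textbf{351} (1999), 2997--3071.

\bibitem[CJ86]{CJ}
G.~Cherlin and M.~Jarden, \emph{Undecidability of some elementary theories over PAC fields}, Ann. Pure Appl. Logic \textbf{30} (1986), 137--163.

\bibitem[Den78]{Denef}
J.~Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. \textbf{242} (1978), 391--399.

\bibitem[FJ74]{FreyJ}
G.~Frey and M.~Jarden, \emph{Approximation theory and the rank of abelian varieties over large algebraic fields}, Proc. London Math. Soc. (3) \textbf{28} (1974), 112--128.

\bibitem[FJ08]{FJ}
M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, third ed., Springer, Berlin, 2008.

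\bibitem[Jar75]{Jarden}
M.~Jarden, \emph{Roots of unity over large algebraic fields}, Math. Ann. \textbf{213} (1975), 109--127.

\bibitem[JK75]{JK}
M.~Jarden and U.~Kiehne, \emph{The elementary theory of algebraic fields of finite corank}, Invent. Math. \textbf{30} (1975), 275--294.

\bibitem[KR92]{KR}
K.~H. Kim and F.~W. Roush, \emph{Diophantine undecidability of $\mathbb{C}(t_1, t_2)$}, J. Algebra \textbf{150} (1992), 35--44.

\bibitem[Mat70]{Mat}
Yu.~V. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[Phe91]{Pheidas}
T.~Pheidas, \emph{Hilbert's tenth problem for fields of rational functions over finite fields}, Invent. Math. \textbf{103} (1991), 1--8.

\bibitem[PPV10]{PPV}
H.~Pasten, T.~Pheidas, and X.~Vidaux, \emph{A survey on B\"uchi's problem: new presentations and open problems}, J. Math. Sci. \textbf{171} (2010), 765--781.

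\bibitem[PSW20]{PSW}
G.~Pogudin, T.~Scanlon, and M.~Wibmer, \emph{Solving difference equations in sequences: universality and undecidability}, Forum Math. Sigma \textbf{8} (2020), e33.

\bibitem[Rob49]{Robinson}
J.~Robinson, \emph{Definability and decision problems in arithmetic}, J. Symbolic Logic \textbf{14} (1949), 98--114.

\bibitem[Shl07]{Shlapentokh}
A.~Shlapentokh, \emph{Hilbert's tenth problem: Diophantine classes and extensions to global fields}, Cambridge University Press, Cambridge, 2007.

\bibitem[Voi21]{Voight}
J.~Voight, \emph{Quaternion algebras}, Graduate Texts in Mathematics, vol.~288, Springer, Cham, 2021.

\bibitem[Zou18]{Zou}
T.~Zou, \emph{Pseudofinite difference fields and counting dimensions}, 2018, arXiv:1806.10026.

\end{thebibliography}

\end{document}
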